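\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\wB}{\widetilde B}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\cHom}{\mathcal{H}\mathit{om}}
\newcommand{\cEnd}{\mathcal{E}\mathit{nd}}
\newcommand{\cExt}{\mathcal{E}\mathit{xt}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\coker}{\operatorname{coker}}
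\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gys}{\operatorname{Gys}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}
\numberwithin{equation}{section}

\title{Cubic sixfolds containing a three-plane and rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Which smooth complex cubic hypersurfaces are rational, and can their cohomology tell us?
In dimension four, one productive method is to fiber the cubic over $\bP^2$ in rational
surfaces and look for a multisection of suitable degree. This was done with quadrics by
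Hassett \cite{Has99}, with sextic del Pezzo surfaces by Addington, Hassett, Tschinkel, and
V\'arilly-Alvarado \cite{AHTV}, and with nodal sextic del Pezzo surfaces by Hassett \cite{Has24}.
Each time, the multisection exists as soon as a suitable Hodge class does, and countably many
rational families result. The step from classes to cycles is the integral Hodge conjecture,
known for cubic fourfolds \cite{Voi13} and for codimension-two cycles on quadric bundles over
surfaces \cite{CTV}. In the opposite direction, the very general cubic fourfold is irrational
\cite{KKPY}; see \cite{Gue,OAI} for further restrictions on the rational ones.

Beyond dimension four, the rational examples we are aware of contain some specific subvariety,
such as two disjoint linear spaces of half the dimension, or a variety with one apparent double
point \cite{CMR}. Each such construction accounts for finitely many families in a given dimension.
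(Stably rational examples appear in \cite{TZ}.) The obstacle to the fibration method is that the
base now has dimension at least three, and the results just quoted no longer turn Hodge classes
into multisections.

We overcome this in dimension six. Let $X\subset\bP^7$ be a smooth cubic containing a three-plane
$\Pi\simeq\bP^3$; such pairs have $52$ moduli. Let $Q$ be the quadric threefold residual to $\Pi$
in a linear section. We prove that \emph{the integral Hodge conjecture holds for every such $X$}.
Consequently, \emph{$X$ is rational whenever it has a Hodge class meeting $Q$ with odd intersection
number}. This gives infinitely many $44$-dimensional families of rational cubic sixfolds, whose
union is dense in the $52$-dimensional moduli space for the Euclidean topology. See
Theorems~\ref{theo:IHC} and \ref{theo:critrat} and Corollary~\ref{coro:dense}.
We prove no irrationality statement, and sixfolds without a three-plane are not treated.

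\

Section~\ref{sect:RC} describes the quadric bundle and reduces rationality to the existence of a
cycle. Section~\ref{sect:HT} states the main results and derives them from a variational
statement, Proposition~\ref{prop:var}. Section~\ref{sect:CM} translates that statement into a
problem on modules over a Clifford algebra on $\bP^3$. Section~\ref{sect:mod} solves this problem,
relying on a general fact about rational curves that is proved in Section~\ref{sect:back}.

In outline, the argument runs as follows. Algebraic classes on $X$ are represented by modules over
the even Clifford algebra (\S\ref{subsect:cycles}). Their obstruction spaces are usually very
large. Since the discriminant has degree $7<8$, we can shrink them by elementary modifications
along rational curves, until only $8=h^{2,4}(X)$ dimensions remain (\S\ref{subsect:kill}). The
modified module is semiregular, so its class stays algebraic along its Hodge locus
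(\S\ref{subsect:semireg}). Hodge loci have codimension at most eight and meet one another
abundantly (\S\ref{subsect:trans}). This allows algebraicity to spread from the class of a single
three-plane disjoint from $\Pi$ to all Hodge classes (\S\ref{subsect:prop}).

Several ideas come from earlier work. Removing obstructions by elementary transformations, and then
deforming from a Noether--Lefschetz locus, is de Jong's approach to the period-index problem on
surfaces \cite{dJ}. Deformation of objects in derived categories was applied to integral Hodge
classes by Perry \cite{Per}, and to the index of Brauer classes by Hotchkiss and Perry
\cite{Hot,HP}. We use Green's density criterion much as Voisin does in \cite{Voi06}, and
Section~\ref{sect:back} adapts the injectivity of the Penrose transform \cite{EPW}. The main new
ingredient is Theorem~\ref{theo:small}.

\section{Rationality construction}\label{sect:RC}
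The base field is $\bC$ throughout.

\subsection{Quadric threefold bundles}
Let $X\subset\bP^7$ be a smooth cubic with hyperplane class $h$, containing a three-plane $\Pi$.
Projection from $\Pi$ gives
$$W:=\Bl_\Pi(\bP^7)=\bP(\cE)\longrightarrow\bP^3,\qquad \cE=\cO^{4}\oplus\cO(-1).$$
Write $\ell$ for the pull-back of the hyperplane class of $\bP^3$. The smooth variety
$Y=\Bl_\Pi(X)\subset W$ is a member of the very ample linear series $|2h+\ell|$. It is defined
by a quadratic form
$$q:\Sym^2\cE\rightarrow\cO(1).$$
A smooth cubic sixfold contains no $\bP^4$, so $q$ vanishes on no fiber of $\cE$, and
$$\pi:Y\rightarrow\bP^3$$
is a flat family of quadric threefolds. The fibers have class $Q=h^3-[\Pi]$ in $X$. The general
fiber is smooth, and $D=\{\det q=0\}$ is a surface of degree seven.

\begin{prop}\label{prop:disc}
The locus where $q$ has corank at least two has dimension at most one. Away from it, $D$ is smooth.
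\end{prop}
\begin{proof}
For $y\in D$, consider the derivative of $q$ along its kernel,
$$T_y\bP^3\rightarrow\Sym^2(\ker q_y)^\vee .$$
Since $Y$ is smooth, the quadrics in the image have no common zero on $\bP(\ker q_y)$. In corank
one this says that $\det q$ has nonzero differential. Suppose the corank were constant and at least
two along a locally closed surface. The derivative would vanish on its tangent planes, so the image
would be spanned by one quadric in at least two variables. Such a quadric has a zero.
\end{proof}

\subsection{Rationality proof}
The following is the argument of \cite{Has99}, two dimensions higher.

\begin{prop}\label{prop:makerat}
If $X$ carries an algebraic three-cycle $M$ with $M\cdot Q$ odd, then $\pi$ has a rational section
and $X$ is rational.
\end{prop}
\begin{proof}
Some component of the pull-back of $M$ to $Y$ has odd degree over $\bP^3$. Thus the generic fiber
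of $\pi$, a smooth quadric, has a closed point of odd degree. By Springer's theorem it has a
rational point, and so it is rational over $\bC(\bP^3)$.
\end{proof}

\section{Hodge theory}\label{sect:HT}

\subsection{Statement of results}

\begin{theo}\label{theo:IHC}
Let $X$ be a smooth complex cubic sixfold containing a three-plane. Then every integral Hodge class
on $X$ is the class of an algebraic cycle with integer coefficients.
\end{theo}

Outside the middle degree, the cohomology is generated by powers of $h$ and linear subspaces of
$\Pi$. So only $H^6(X,\bZ)$ is at issue. With Proposition~\ref{prop:makerat} we obtain:

\begin{theo}\label{theo:critrat}
Let $X$ be a smooth complex cubic sixfold containing a three-plane $\Pi$. The quadric bundle $\pi$
has a rational section if and only if there is a Hodge class $\gamma\in H^6(X,\bZ)$ with
$\gamma\cdot(h^3-[\Pi])$ odd. In that case $X$ is rational.
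\end{theo}

Fix $\Pi$. The cubic forms vanishing on it make up a vector space of dimension $100$; let $B$ be
the open subset defining smooth cubics. The stabilizer of $\Pi$ in $\mathrm{GL}_8$ has dimension
$48$, so the pairs $(X,\Pi)$ have $52$ moduli.

\begin{coro}\label{coro:dense}
There are infinitely many irreducible subvarieties of dimension $44$ in the moduli space of pairs
$(X,\Pi)$ that parametrize rational cubic sixfolds. Their union is dense in the Euclidean topology.
\end{coro}

Let $\wB$ be the universal cover of $B$. For $b\in\wB$, parallel transport identifies the groups
$$H=H^6(X_b,\bZ)/K,\qquad K=\bZ h^3+\bZ[\Pi].$$
We will see that $H$ is torsion-free. Its nonzero Hodge numbers are $h^{4,2}=h^{2,4}=8$ and
$h^{3,3}=69$. A class in $H$ is \emph{algebraic at $b$} if one of its lifts, equivalently each of
them, is the class of an integral cycle on $X_b$.

For $\lambda\in H_\bR$, let $Z_\lambda\subset\wB$ be the locus where $\lambda$ has type $(3,3)$.
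It is the zero set of a holomorphic section of a vector bundle with fiber $H_\bC/F^3=H^{2,4}$. So
each of its components has codimension at most eight. At $b\in Z_\lambda$ this section has a
differential
$$\nabla\lambda:T_b\wB\rightarrow H^{2,4}.$$
Given a locally closed complex submanifold $T\ni b$, we call $\lambda$ \emph{transverse to $T$ at
$b$} if $\nabla\lambda$ maps $T_bT$ onto $H^{2,4}$. When $T=\wB$ we say that $\lambda$ is
\emph{nondegenerate at $b$}.

\begin{prop}\label{prop:var}
Let $\gamma\in H$, let $Z$ be an irreducible component of $Z_\gamma$ with its reduced structure,
and let $b$ be a smooth point of $Z$. Assume that $\gamma$ is algebraic at $b$, and that some class
in $H$ is of type $(3,3)$ and nondegenerate at $b$. Then $\gamma$ is algebraic at every point of $Z$.
\end{prop}

This is proved in Sections~\ref{sect:CM}--\ref{sect:back}. The rest of the present section deduces
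Theorem~\ref{theo:IHC} and Corollary~\ref{coro:dense} from it.

\subsection{Lattices and monodromy}\label{subsect:lattice}
The intersection form on $K$ is
$$\begin{array}{r|cc} & h^3&\Pi\\ \hline h^3&3&1\\ \Pi&1&-5\end{array}.$$
In particular $Q\cdot h^3=2$ and $Q\cdot\Pi=6$, so the parity of $\gamma\cdot Q$ makes sense for
$\gamma\in H$.

Call a class on $Y$ \emph{ambient} if it is restricted from $W$. By the Lefschetz theorems, all
rational classes of degree other than six are ambient. Let $e=h-\ell$ be the exceptional divisor.
The ambient part of $H^6(Y,\bZ)$ is spanned by $h^3,eh^2,e^2h,e^3$. Push-forward to $H^6(X,\bZ)$ is
surjective, has kernel spanned by $eh^2$ and $e^2h$, and sends $e^3$ to $[\Pi]$. Hence
$$H=H^6(Y,\bZ)/H^6(W,\bZ),$$
which is torsion-free by the Lefschetz hyperplane theorem.

The vanishing lattice of $Y\subset W$ is the pull-back of $K^\perp$. It is generated by the
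vanishing cycles, these are conjugate up to sign under $\pi_1(B)$, and
$K^\perp_\bQ\simeq H_\bQ$ is an irreducible representation of $\pi_1(B)$ \cite[Ch.~2--3]{VoiII}.
Since $H^{2,4}\neq0$, irreducibility gives
\begin{equation}\label{eqn:NL}
\text{if $\gamma\in H_\bQ$ has type $(3,3)$ on a nonempty open subset of $\wB$, then }\gamma=0.
\end{equation}

The Fermat cubic $\sum_{i=0}^3(x_i^3+y_i^3)=0$ contains the three-planes
$$\Pi_a=\{x_i+\zeta^{a_i}y_i=0,\ i=0,\ldots,3\},\qquad a\in(\bZ/3\bZ)^4,$$
where $\zeta$ is a primitive cube root of unity. Take $\Pi=\Pi_{0000}$ and $\Pi'=\Pi_{1111}$.
These are disjoint.

\begin{lemm}\label{lemm:orbit}
The monodromy orbit of $[\Pi']$ generates $H$.
\end{lemm}
\begin{proof}
By the Picard--Lefschetz formula and the conjugacy of vanishing cycles, the subgroup generated by
the orbit contains $(\Pi'\cdot\delta)\delta'$ for any two vanishing cycles $\delta,\delta'$. The
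class $\Pi_{1222}-\Pi_{2222}$ lies in $K^\perp$ and has intersection number one with $\Pi'$. So the
integers $\Pi'\cdot\delta$ generate $\bZ$, and the subgroup contains $K^\perp$. Finally, pairing
with $(h^3,\Pi)$ identifies
$$H/K^\perp=K^\vee/K=\bZ^2/\left<(3,1),(1,-5)\right>.$$
This group is generated by $(1,0)$, the image of $\Pi'$.
\end{proof}

\subsection{Multiples of Hodge classes}
The Hodge conjecture with rational coefficients is known for cubic sixfolds. We need the usual
proof with a uniform denominator.

\begin{lemm}\label{lemm:n}
There is an integer $n>0$ such that, for every $b\in\wB$ and every $\gamma\in H$ of type $(3,3)$ at
$b$, the class $n\gamma$ is algebraic at $b$.
\end{lemm}
\begin{proof}
A smooth cubic sixfold has $\CH_0\otimes\bQ\simeq\CH_1\otimes\bQ\simeq\bQ$ \cite{ELV}. Apply the
generalized decomposition of the diagonal \cite[Thm.~10.29]{VoiII} to the geometric generic fiber
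over $B$. For some $n>0$, the cycle $n\Delta$ is rationally equivalent to an integral combination
of subvarieties $V\subset X\times X$, each satisfying
$$\dim p_2(V)\le1\quad\text{or}\quad\dim p_1(V)\le4.$$
This specializes to every $X_b$, with the same $n$.

In the first case $V^*\gamma=0$. In the second, $V^*\gamma$ is the push-forward of an integral Hodge
class in $H_6$ of a resolution of $p_1(V)$. That resolution has dimension at most four, so the class
is algebraic by the Lefschetz theorem on $(1,1)$-classes.
\end{proof}

We fix such an $n$.

\subsection{Transversality of Hodge loci}\label{subsect:trans}

\begin{lemm}\label{lemm:trans}
Let $T\subset\wB$ be a complex submanifold of codimension at most $20$, and let $b\in T$. The
classes transverse to $T$ at $b$ form a dense open subset of $H^{3,3}_{b,\bR}$.
\end{lemm}
\begin{proof}
Let $R$ be the Jacobian ring of $X_b$. It is a complete intersection of eight quadrics, with
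$\dim R_k=\binom8k$. By Griffiths' theory \cite[Ch.~6]{VoiII}, we may represent $\lambda$ by an
element of $R_4$, and $\nabla\lambda$ is induced, up to a nonzero constant, by the multiplication
map $\lambda:R_3\rightarrow R_7$.

The quotient of $R$ by the ideal of $\Pi$ is a complete intersection of four quadrics in four
variables, so it has dimension four in degree three. Hence the image $V\subset R_3$ of $T_bT$ has
codimension at most $24$.

For $0\neq l\in R_1$, the ring $R/lR$ is a quotient of a complete intersection of seven quadrics in
seven variables. Therefore $\dim lR_3\ge70-35=35$, and $\dim lV\ge11$. By Macaulay duality,
$\lambda V\neq R_7$ exactly when $\lambda$ is orthogonal to $lV\subset R_4$ for some $l\ne 0$. Since
$l$ varies in $\bP^7$, such $\lambda$ form a proper Zariski-closed subset of $H^{3,3}$. The real
classes outside it are open and dense.
\end{proof}

We will use two elementary observations repeatedly; together they are Green's density criterion
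\cite[\S5.3.4]{VoiII}.
\begin{itemize}
\item Suppose $\lambda$ is transverse to $T$ at $b$. By the implicit function theorem, $b$ has a
neighborhood in which $Z_{\lambda'}$, for $\lambda'$ near $\lambda$, is a connected submanifold of
codimension eight varying smoothly with $\lambda'$. It meets $T$, and any small $C^1$ perturbation
of $T$, transversally at points near $b$.
\item The rays through the elements of any coset of a finite-index subgroup of $H$ are dense in
$H_\bR$.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{coro:dense}, given Theorem~\ref{theo:critrat}]
We have $\Pi'\cdot Q=1$. Apply the observations to $T=\wB$ and the coset $[\Pi']+2H$. Arbitrarily
near any point of $\wB$, we find a point with a nondegenerate Hodge class $\gamma$ such that
$\gamma\cdot Q$ is odd. There $Z_\gamma$ has codimension exactly eight. The component through this
point has algebraic image in $B$ \cite{CDK}, and it parametrizes rational cubics. Finitely many
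such images cannot be dense.
\end{proof}

\subsection{Propagating algebraic classes}\label{subsect:prop}
Call a coset $\rho\in H/nH$ \emph{realized} if some $\gamma\in\rho$ is algebraic at all points of a
nonempty complex submanifold of $\wB$ of codimension at most $20$.

\begin{prop}\label{prop:spread}
Let $\rho$ be realized, and let $T\subset\wB$ be any nonempty complex submanifold of codimension at
most $20$. Then there are $b\in T$ and $\gamma\in\rho$ such that $\gamma$ is algebraic at $b$ and
transverse to $T$ at $b$.
\end{prop}
\begin{proof}
Consider the real manifold
$$\cM=\{(b,\lambda): b\in\wB,\ \lambda\in H^{3,3}_{b,\bR}\text{ nondegenerate at }b\}.$$
Its projection to $\wB$ is open, and surjective by Lemma~\ref{lemm:trans}. Its projection to $H_\bR$
is a submersion; we call the connected components of the fibers \emph{leaves}. Let $\Omega$ be the
closure in $\cM$ of the set of points $(b,t\gamma)\in\cM$ with $t>0$ and $\gamma\in\rho$ algebraic
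at $b$. That set is a union of leaves by Proposition~\ref{prop:var}, and hence so is $\Omega$. We
show that $\Omega=\cM$.

\emph{Step 1.} Let $T'$ be a submanifold of codimension at most $20$ through $b$. Suppose that near
$b$ it is a $C^1$ limit of submanifolds $T_i$, and that a class $\gamma_i\in\rho$ is algebraic
along $T_i$. We claim that $\Omega$ contains the whole fiber of $\cM$ over $b$.

Take $\lambda$ transverse to $T'$ at $b$. Choose $i$ large, and choose $\delta\in H$ and $t>0$ with
$t\delta$ close to $\lambda$. Then there is a point $b'\in T_i\cap Z_\delta$ close to $b$. By
Lemma~\ref{lemm:n}, the classes $\gamma_i+kn\delta\in\rho$ are algebraic at $b'$. Letting
$k\rightarrow\infty$ gives $(b',t\delta)\in\Omega$. Hence $(b,\lambda)\in\Omega$, and the claim
follows from Lemma~\ref{lemm:trans}.

\emph{Step 2.} Since $\rho$ is realized, Step 1 with a constant sequence shows that $\Omega$ is
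nonempty. If $(b,\lambda)=\lim(b_i,t_i\gamma_i)$ is a point of $\Omega$, then Step 1 applies near
$b$ to $T'=Z_\lambda$ and $T_i=Z_{\gamma_i}$. Thus $\Omega$ is the preimage of a nonempty closed
subset $A\subset\wB$.

\emph{Step 3.} We check that $A$ is open. Let $b\in A$ and choose $(b,\lambda)\in\cM$. Near $b$, the
submanifold $T'=Z_\lambda$ lies in $A$. Choose $\lambda'$ transverse to $T'$ at $b$. Every $b''$
near $b$ has a real $(3,3)$-class $\lambda''$ near $\lambda'$. The leaf through $(b'',\lambda'')$
passes over a point of $T'$, so $b''\in A$. Since $\wB$ is connected, $\Omega=\cM$.

Now choose $b_0\in T$ and $\lambda$ transverse to $T$ at $b_0$. Approximate $(b_0,\lambda)$ by
$(b_1,t\gamma)$, with $\gamma\in\rho$ algebraic at $b_1$. The leaf through this point meets $T$
transversally, and $\gamma$ is algebraic all along it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:IHC}]
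First we show that every coset is realized. Let $\rho_1,\rho_2$ be realized. By
Propositions~\ref{prop:spread} and \ref{prop:var}, some $\gamma_1\in\rho_1$ is algebraic on a
submanifold $T_1$ of codimension eight. Applying them again with $T=T_1$, some $\gamma_2\in\rho_2$
is algebraic on a submanifold of codimension eight in $T_1$. So $\rho_1-\rho_2$ is realized, in
codimension $16$.

Thus the realized cosets form a subgroup, which is clearly invariant under monodromy. It contains
the coset of $[\Pi']$, because containing $\Pi'$ imposes $20$ linear conditions on $B$. By
Lemma~\ref{lemm:orbit} it is all of $H/nH$.

Now let $\gamma\in H$ be of type $(3,3)$ at $b_0$, and let $Z$ be a component of $Z_\gamma$ through
$b_0$. Apply Proposition~\ref{prop:spread} to the smooth locus of $Z$. We get a smooth point
$b\in Z$ and a class $\gamma'\in\gamma+nH$ that is algebraic and nondegenerate at $b$. Write
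$\gamma-\gamma'=n\delta$. Then $\delta$ has type $(3,3)$ at $b$, so $\gamma$ is algebraic at $b$ by
Lemma~\ref{lemm:n}. By Proposition~\ref{prop:var}, $\gamma$ is algebraic at $b_0$.
\end{proof}

\section{Clifford modules and semiregularity}\label{sect:CM}
We fix a point $b\in\wB$, with cubic $X$ and quadric bundle $\pi:Y\rightarrow\bP^3$.

\subsection{The Clifford algebra and its trace}\label{subsect:trace}
Let
$$\cA=\cO\oplus({\textstyle\bigwedge^2}\cE)(-1)\oplus({\textstyle\bigwedge^4}\cE)(-2)$$
be the even Clifford algebra of $q$ \cite{Kuz}, decomposed by antisymmetrization. A \emph{module}
is a coherent right $\cA$-module. Homomorphisms and extensions of modules are taken over $\cA$.

Away from $D$, the algebra $\cA$ is Azumaya of degree four. At a point of corank one, let
$\mathfrak o$ be the completed local ring and $t$ an equation for $D$. Diagonalizing $q$ shows that
\begin{equation}\label{eqn:order}
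\cA\otimes\mathfrak o\simeq M_2(\mathfrak o)\otimes_{\mathfrak o}
\begin{pmatrix}\mathfrak o&\mathfrak o\\ t\mathfrak o&\mathfrak o\end{pmatrix}.
\end{equation}

Identify $(\bigwedge^4\cE)(-2)=\cE^\vee(-3)$, and define a quotient sheaf of $\cA$ by
$$\Theta=\cO\oplus\coker\left(q:\cE(-4)\rightarrow\cE^\vee(-3)\right).$$
Let $[\cA,\cA]$ denote the $\cO$-span of the commutators.

\begin{lemm}\label{lemm:theta}
The sheaf $\Theta$ has projective dimension one, and $h^2(\Theta)=8$. The map
$\cA\rightarrow\Theta$ induces a surjection $\cA/[\cA,\cA]\rightarrow\Theta$, which is an
isomorphism where $q$ has corank at most one.
\end{lemm}
\begin{proof}
The map $\cE(-4)\rightarrow\cE^\vee(-3)$ is injective, and its target has no cohomology. So
$$H^2(\Theta)\simeq H^3(\cE(-4))=H^3(\cO(-4))^4\oplus H^3(\cO(-5))\simeq\bC^8 .$$

We work locally for the rest. The algebra $\cA$ is generated by $\bigwedge^2\cE$, so
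$[\cA,\cA]=[\bigwedge^2\cE,\cA]$. Commutator with $u\wedge u'$ is, up to a constant, the derivation
extending the traceless endomorphism
$$w\mapsto q(u',w)u-q(u,w)u'.$$
It kills $\cO$ and preserves $\bigwedge^2\cE$. It maps $\bigwedge^4\cE\simeq\cE^\vee$ into the span
of $q(u,\cdot)$ and $q(u',\cdot)$. Hence commutators vanish in $\Theta$.

Away from $D$, both $\cA/[\cA,\cA]$ and $\Theta$ are invertible. At a point of corank one,
(\ref{eqn:order}) gives
\begin{equation}\label{eqn:cocenter}
(\cA/[\cA,\cA])\otimes\mathfrak o=\mathfrak o^2/\mathfrak o\cdot(t,-t)
\simeq\mathfrak o\oplus\mathfrak o/t\simeq\Theta\otimes\mathfrak o .
\end{equation}
A surjection between isomorphic finitely generated modules is bijective.
\end{proof}

A locally projective module $E$ has a trace
$$\cEnd(E)=E\otimes_\cA\cHom(E,\cA)\rightarrow\cA/[\cA,\cA]\rightarrow\Theta .$$
We call $E$ a \emph{local generator} if $\cA$ is locally a direct summand of a sum of copies of
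$E$. The trace is then surjective, and we get an exact sequence
\begin{equation}\label{eqn:G}
0\rightarrow\cG\rightarrow\cEnd(E)\rightarrow\Theta\rightarrow0
\end{equation}
in which $\cG$ is a vector bundle on $\bP^3$.

\subsection{From modules to cycles}\label{subsect:cycles}
Kuznetsov \cite[Thm.~4.2]{Kuz} constructs, for a flat quadric fibration, a fully faithful functor
$$\Phi:D^b(\bP^3,\cA)\rightarrow D^b(Y),\qquad \Phi(F)=\pi^*F\otimes^{\mathbf L}_\cA\cS .$$
Its image and three twists of $\pi^*D^b(\bP^3)$ by powers of $\cO_Y(h)$ form a semiorthogonal
decomposition. On $W$, the sheaf $\cS$ has a two-term resolution by twists of the even and odd
parts of the Clifford algebra, with differential given by Clifford multiplication
\cite[\S4]{Kuz}.

The square of Clifford multiplication is the equation of $Y$. Since $\pi$ is flat, this equation
is a nonzerodivisor on every sheaf pulled back from $\bP^3$. Hence $\Phi$ takes modules to coherent
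sheaves. In particular, $\Ext^j$ between modules vanishes for $j>6$. Testing against modules
supported at points, we see that every module has local projective dimension at most six.

For a module $F$, let $v(F)\in H_\bQ$ be the image of $\ch_3(\Phi(F))$. It is additive in exact
sequences.

\begin{prop}\label{prop:v}
\leavevmode
\begin{enumerate}
\item The image of $\ch_3:K_0(Y)\rightarrow H_\bQ$ is the group of algebraic classes in $H$.
\item We have $v(F(m))=v(F)$ for all $m$.
\item If $F$ deforms with $X$ over a neighborhood of $b$ in $\wB$, then $v(F)=0$. In particular
$v(\cA)=0$.
\item Every algebraic class in $H$ is $v(F)$ for some locally projective $F$.
\end{enumerate}
\end{prop}
\begin{proof}
The variety $Y$ is rationally connected and $H^3(Y,\bZ)=0$. So $\CH^2(Y)$ injects into
$H^4(Y,\bZ)=H^4(W,\bZ)$ by \cite[Thm.~1]{BS}. Thus $\CH^i(Y)$ consists of polynomials in $h$ and
$\ell$ for $i\le2$. It follows that $K_0(Y)$ is generated by classes restricted from $W$ and
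sheaves supported in codimension at least three. For such a sheaf, $\ch_3$ is the class of its
support cycle of codimension three. This proves (1).

Twisting changes $\ch_3$ by an ambient class, because $\ch_0,\ch_1,\ch_2$ are ambient. This is (2).
Statement (3) follows from (\ref{eqn:NL}).

By (1) and the semiorthogonal decomposition, the classes $v(F)$ generate the group of algebraic
classes. Replacing $F$ by the kernel of a surjection $\cA(-m)^r\rightarrow F$ changes the sign of
$v(F)$. Six or more such steps produce a locally projective module. Taking direct sums gives (4).
\end{proof}

\subsection{Semiregular modules}\label{subsect:semireg}
The next result is the heart of the paper. Its proof occupies Section~\ref{sect:mod}.

\begin{theo}\label{theo:small}
Let $\gamma_1,\gamma_2\in H$ be algebraic at $b$. There exist a locally projective module $E$ and a
submodule $\iota:E'\hookrightarrow E$ such that:
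\begin{enumerate}
\item $v(E')=\gamma_1+\gamma_2$, and $E$ has a direct summand $M_1$ with $v(M_1)=\gamma_1$;
\item $\iota_*:\Ext^2(E,E')\rightarrow\Ext^2(E,E)$ is bijective;
\item $\dim\Ext^2(E',E')\le8$.
\end{enumerate}
\end{theo}

For a coherent sheaf $\cF$ on $Y$ with Atiyah class $\At(\cF)$, consider the component
$$\sigma_\cF:\Ext^2(\cF,\cF)\rightarrow H^4(Y,\Omega^2_Y)=H^{2,4},\qquad
a\mapsto\tfrac12\Tr\left(\At(\cF)^2\circ a\right),$$
of the semiregularity map of Buchweitz and Flenner \cite{BF}. We use three of its properties.
\begin{itemize}
\item If $\iota:\cF'\rightarrow\cF$ is a homomorphism and $a\in\Ext^2(\cF,\cF')$, then
$\sigma_{\cF'}(a\iota)=\sigma_\cF(\iota a)$. This follows from naturality of the Atiyah class and
cyclicity of the trace.
\item For $\kappa\in H^1(Y,T_Y)$ we have
$\sigma_\cF(\kappa\lrcorner\At(\cF))=\pm\kappa\lrcorner\ch_3(\cF)$ \cite[\S4]{BF}.
\item Suppose that $\sigma_\cF$ is injective, and that $\ch(\cF)$ remains of Hodge type in a
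deformation of $Y$ over a smooth analytic germ. Then $\cF$ extends to a flat family of coherent
sheaves over that germ \cite[Thm.~5.1 and its proof]{BF}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:var}]
Let $\lambda\in H$ be of type $(3,3)$ and nondegenerate at $b$. By Lemma~\ref{lemm:n}, the classes
$\gamma_1=n\lambda$ and $\gamma_2=\gamma-n\lambda$ are algebraic at $b$. Take $E'\subset E$ as in
Theorem~\ref{theo:small}.

By Griffiths' formula, $\nabla\gamma_1$ is given by contracting Kodaira--Spencer classes with
$\gamma_1$. So the second property shows that $\sigma_{\Phi(M_1)}$ is surjective, and hence so is
$\sigma_{\Phi(E)}$. By the first property and Theorem~\ref{theo:small}(2), $\sigma_{\Phi(E')}$ is
surjective too. Its target has dimension eight and its source has dimension at most eight. It is
therefore injective.

The Chern character of $\Phi(E')$ equals $\gamma$ up to ambient classes, so it remains of Hodge type
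along $Z$. Thus $\Phi(E')$ deforms over a neighborhood of $b$ in $Z$. On that neighborhood $\gamma$
is algebraic, by Proposition~\ref{prop:v}(1). The locus in $\wB$ where $\gamma$ is algebraic is a
countable union of closed analytic subsets, since relative Chow varieties have proper components.
One of these subsets contains an open subset of $Z$, and hence all of $Z$.
\end{proof}

\section{Modifications along rational curves}\label{sect:mod}

\subsection{Spinor modules}
Let $\cR$ be the variety of smooth rational curves $C\subset\bP^3$ of degree ten that meet $D$
transversally, and only at points of corank one. It is irreducible, and nonempty by
Proposition~\ref{prop:disc}. For $C\in\cR$ put
$$\Sigma=C\cap D,\qquad\Lambda=\det N_{C/\bP^3},\qquad\text{so that}\qquad
|\Sigma|=70,\quad\deg\Lambda=38.$$
We write $F_C$ for restriction to $C$. The notation $\tw k$ means twisting by the line bundle of
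degree $k$ on $C\simeq\bP^1$, while $(m)$ always refers to $\cO_{\bP^3}(m)$.

By (\ref{eqn:order}), the order $\cA_C$ is hereditary. By Tsen's theorem, it is generically a
matrix algebra. A \emph{spinor module} on $C$ is an $\cA_C$-module that is locally free of rank
four over $\cO_C$. Such modules exist, are locally projective over $\cA_C$, and have endomorphism
sheaf $\cO_C$.

Over the completed local ring of $C$ at $p\in\Sigma$ there are two spinor modules $P_+$ and $P_-$,
up to isomorphism. The algebra itself is $P_+^2\oplus P_-^2$, and the nonzero submodules of $P_+$
form a chain
$$P_+\supset P_-\supset tP_+\supset tP_-\supset\cdots.$$
Given a spinor module $L$ and $S\subset\Sigma$, let $L_S\subset L$ be obtained by passing to the
maximal submodule at each point of $S$. We write $L_p$ for $L_{\{p\}}$. Then
\begin{equation}\label{eqn:homs}
\cHom(L_S,L_{S'})=\cO_C(-(S'\setminus S)),
\end{equation}
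and composition is multiplication of functions.

\begin{lemm}\label{lemm:deform}
A spinor module $L$ extends, \'etale locally on the base, over any deformation of $C$ and $X$.
In particular $v(L)=0$.
\end{lemm}
\begin{proof}
Write $L$ as a quotient of $\cA_C(-m)^r$ with $m\gg0$, and let $J$ be the kernel. We have
$\Ext^2_{\cA_C}(L,L)=H^2(\cO_C)=0$, hence $\Ext^1_{\cA_C}(J,L)=0$. So the relative Quot scheme is
smooth over the base at this point. The last assertion follows from Proposition~\ref{prop:v}(3).
\end{proof}

Let $E$ be a locally projective local generator on $\bP^3$, and let $L$ be a spinor module on $C$.
We describe the restriction of (\ref{eqn:G}) to $C$, which is still exact. At $p\in\Sigma$, label
the two local modules so that $L\simeq P_+$, and write $E_C\simeq P_+^{a}\oplus P_-^{a'}$. An
endomorphism of $E_C$ is locally a block matrix
$$u=\begin{pmatrix}u_{++}&u_{+-}\\ t\,u_{-+}&u_{--}\end{pmatrix}.$$
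Put $r_p(u)=u_{--}(p)\in M_{a'}(\bC)$. The ordinary trace of these matrices is the local form of the
reduced trace $\tr:\cEnd(E_C)\rightarrow\cO_C$. By (\ref{eqn:cocenter}),
\begin{equation}\label{eqn:GC}
\cG_C=\{u:\ \tr u=0\text{ and }\Tr r_p(u)=0\text{ for all }p\in\Sigma\}.
\end{equation}
Composition $(\phi,\psi)\mapsto\psi\phi$ identifies $\cHom(E_C,L)\otimes\cHom(L,E_C)$ with the ideal
\begin{equation}\label{eqn:IL}
\cI_L=\{u:\ r_p(u)=0\text{ for all }p\in\Sigma\}\subset\cEnd(E_C),
\end{equation}
and $\tr(\psi\phi)=\phi\psi$. The ideal $\cI_{L_p}$ has the same description, except that the
condition at $p$ becomes $u_{++}(p)=0$.

\subsection{Modules with prescribed restriction}
Fix $C_0\in\cR$ and a spinor module $L$ on it. Put
$$V=\bigoplus_{S\subset\Sigma,\ |S|=35}L_S\tw{-1}^{\oplus2}.$$
Each $p\in\Sigma$ belongs to exactly half of the sets $S$. So $V$ is locally isomorphic to
$\cA_{C_0}^{\,r}$, with $r=\frac12\binom{70}{35}$.

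\begin{lemm}\label{lemm:E0}
There is a locally projective local generator $E_0$ on $\bP^3$ with $v(E_0)=0$ and
$E_0|_{C_0}\simeq V^{40}$.
\end{lemm}
\begin{proof}
For $m\gg0$, a general map $V\rightarrow\cA_{C_0}(m)^r$ is an isomorphism near $\Sigma$. Away from
$\Sigma$, Morita equivalence presents it locally as a square matrix, and for a general map the
determinant has simple zeros. So the cokernel is a sum of simple modules at $d$ distinct points,
where $d$ grows with $m$.

Choose ten such maps whose cokernels have disjoint supports, and let $\Gamma$ be the union of these
supports. At a point off $D$, the fiber of $\cA$ is a sum of four simple modules. Taking four copies
of each map therefore gives
\begin{equation}\label{eqn:oncurve}
0\rightarrow V^{40}\rightarrow\cA_{C_0}(m)^{40r}\rightarrow\cA|_\Gamma\rightarrow0.
\end{equation}
Since $|\Gamma|=10d$ with $d$ large, $\Gamma$ is cut out on $C_0$ by a surface $G$ of degree $d$.

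For $m'\gg0$, lift the surjection in (\ref{eqn:oncurve}) to a map
$$\cA(m)^{40r}\rightarrow\cA|_G(m').$$
A lift consists of $40r$ sections of $\cA|_G(m'-m)$ with prescribed values on $\Gamma$. Their values
at any given point of $G\setminus\Gamma$ are unconstrained. The condition that none of these values
be a unit has codimension at least $40r>\dim G$. So for a general lift, at each point of
$G\setminus\Gamma$ one of the sections is a unit. Such a lift is surjective; let $E_0$ be its kernel.

The module $\cA|_G$ has projective dimension one, so $E_0$ is locally projective. It is locally free
over $\cA$ away from $\Gamma$, and $\cA$ is Azumaya along $\Gamma$. Hence $E_0$ is a local
generator. Since $C_0\not\subset G$, its restriction to $C_0$ is $V^{40}$. Finally, $v(E_0)=0$ by
Proposition~\ref{prop:v}.
\end{proof}

Let $L'$ be $L$ or one of the modules $L_p$. By (\ref{eqn:homs}), the bundles
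\begin{equation}\label{eqn:pos}
\cHom(V,L')\quad\text{and}\quad\cHom(L',V)\otimes\Lambda\tw{-2}
\end{equation}
are sums of line bundles of degrees zero and one.

\begin{lemm}\label{lemm:M}
Every algebraic class $\gamma\in H$ is $v(M)$ for a locally projective module $M$ such that
$$\cHom(M_{C_0},L')\quad\text{and}\quad\cHom(L',M_{C_0})\otimes\Lambda\tw{-1}$$
are globally generated, for $L'=L$ and for all $L'=L_p$.
\end{lemm}
\begin{proof}
Choose $F$ locally projective with $v(F)=-\gamma$. For $m\gg0$ put $U=\Hom(E_0,F(m))$, and define
$M$ by the locally split sequence
$$0\rightarrow M\rightarrow U\otimes E_0\rightarrow F(m)\rightarrow0.$$
Then $v(M)=\gamma$. The first bundle in the statement is a quotient of a sum of copies of
$\cHom(V,L')$, so it is globally generated.

For a module $N$, write $\cT(N)=\cHom(L',N_{C_0})\otimes\Lambda\tw{-2}$. It remains to show that
$H^1(\cT(M))=0$. By (\ref{eqn:pos}), the bundle $\cT(E_0)$ is globally generated and has no $H^1$.
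Since $E_0$ is a local generator, the map of sheaves on $\bP^3$
$$\cHom(E_0,F)\otimes H^0(\cT(E_0))\rightarrow\cT(F)$$
is surjective. By Serre vanishing, $U\otimes H^0(\cT(E_0))\rightarrow H^0(\cT(F(m)))$ is surjective
for $m\gg0$. The long exact sequence gives $H^1(\cT(M))=0$.
\end{proof}

Let $M_1$ and $M_2$ be the modules given by Lemma~\ref{lemm:M} for the classes $\gamma_1$ and
$\gamma_2$ of Theorem~\ref{theo:small}. From now on
$$E=M_1\oplus M_2\oplus E_0^{\oplus78},$$
and $\cG$ is the bundle defined by (\ref{eqn:G}). A spinor module $L'$ on a curve $C\in\cR$ is
\emph{good} if:
\begin{enumerate}
\item[(G1)] $\cHom(E_C,L')$ and $\cHom(L',E_C)\otimes\Lambda\tw{-1}$ are globally generated;
\item[(G2)] the composition map
$$\Hom(E_0|_C,L')\otimes\Hom(L',E_0|_C\otimes\Lambda\tw{-1})\rightarrow H^0(\Lambda\tw{-1})$$
is surjective.
\end{enumerate}

\begin{prop}\label{prop:good}
There is a dense open subset $\cR^\circ\subset\cR$ such that each $C\in\cR^\circ$ carries a spinor
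module $L$ for which $L$ and all the $L_p$ are good.
\end{prop}
\begin{proof}
We first treat $C_0$. Condition (G1) holds by (\ref{eqn:pos}) and Lemma~\ref{lemm:M}.

For (G2), let $g_S$ be a binary form with divisor $S$. When $L'=L$, the summand $L_S\tw{-1}$
contributes $g_S\cdot H^0(\cO\tw2)$ to the image. When $L'=L_p$ and $p\in S$, it contributes
$g_{S\setminus p}\cdot H^0(\cO\tw3)$. By Lagrange interpolation, the $g_S$ span the forms of degree
$35$, and the $g_{S\setminus p}$ span those of degree $34$. In both cases we obtain all forms of
degree $37=\deg\Lambda\tw{-1}$.

By Lemma~\ref{lemm:deform}, $L$ extends over an \'etale neighborhood of $C_0$ in $\cR$. We may assume
that the points of $\Sigma$ form sections there, and then the $L_p$ also vary in flat families.
Condition (G1) is open. Where it holds, the spaces in (G2) have constant dimension, so (G2) is open
as well.
\end{proof}

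\subsection{A spanning property}
Let $L'$ be a good spinor module on $C$, and put
$$U=\Hom(E_C,L'),\qquad U'=\Hom(L',E_C\otimes\Lambda).$$
Call $\phi\in U$ \emph{full} if $\phi\circ U'=H^0(\Lambda)$. A full homomorphism is surjective,
since $\Lambda$ is globally generated.

\begin{lemm}\label{lemm:span}
The sections $\psi\phi$, with $\phi\in U$ full, $\psi\in U'$, and $\phi\psi=0$, span the kernel of
$$\tr:H^0(\cI_{L'}\otimes\Lambda)\rightarrow H^0(\Lambda).$$
\end{lemm}
\begin{proof}
For globally generated bundles on $\bP^1$, the sections of a tensor product are spanned by products
of sections. So $U\otimes U'\rightarrow H^0(\cI_{L'}\otimes\Lambda)$ is onto. It therefore suffices
to show that a bilinear form $\beta$ on $U\times U'$ vanishing on the indicated pairs factors
through $(\phi,\psi)\mapsto\phi\psi$.

For each full $\phi$ there is a unique $\eta_\phi\in H^0(\Lambda)^\vee$ with
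$\beta(\phi,\psi)=\eta_\phi(\phi\psi)$. Consider the pairs $(\phi_1,\phi_2)$ for which
\begin{equation}\label{eqn:pair}
U'\rightarrow H^0(\Lambda)^2,\qquad\psi\mapsto(\phi_1\psi,\phi_2\psi),
\end{equation}
is surjective. They form a Zariski-open subset of $U^2$, which we claim is nonempty. By (G2), the
$39$-dimensional space $H^0(\Lambda)$ has a basis of compositions $\alpha_j\alpha'_j$, with
$\alpha_j:E_0|_C\rightarrow L'$ and $\alpha_j':L'\rightarrow E_0|_C\otimes\Lambda$. Let $\phi_1$ be
$(\alpha_j)$ on the first $39$ copies of $E_0$, and let $\phi_2$ be $(\alpha_j)$ on the other $39$,
both extended by zero. This proves the claim.

For a pair in this open set, $\phi_1$, $\phi_2$, and $\phi_1+\phi_2$ are all full, and
$$\eta_{\phi_1+\phi_2}(\phi_1\psi+\phi_2\psi)=\eta_{\phi_1}(\phi_1\psi)+\eta_{\phi_2}(\phi_2\psi).$$
Surjectivity of (\ref{eqn:pair}) forces $\eta_{\phi_1}=\eta_{\phi_2}$. So $\eta_\phi$ equals a fixed
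$\eta$ on a dense subset of $U$, and $\beta(\phi,\psi)=\eta(\phi\psi)$ identically.
\end{proof}

\begin{prop}\label{prop:curve}
Let $C\in\cR^\circ$. Then:
\begin{enumerate}
\item $H^1(\cG_C\otimes\Lambda\tw{-1})=0$;
\item every section of $\cG_C\otimes\Lambda$ is a sum of sections $\psi\phi$, where $\phi$ is a full
homomorphism to a good spinor module and $\phi\psi=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $L$ as in Proposition~\ref{prop:good}, and let $\cI^0_L$ be the kernel of
$\tr:\cI_L\rightarrow\cO_C$. By (G1), $\cI_L\otimes\Lambda\tw{-1}$ has no $H^1$. By (G2), its
sections map onto $H^0(\Lambda\tw{-1})$. Hence $H^1(\cI^0_L\otimes\Lambda\tw{-1})=0$. By
(\ref{eqn:GC}) and (\ref{eqn:IL}), $\cI_L^0$ is a subsheaf of $\cG_C$ with torsion quotient. This
proves (1).

Let $u\in H^0(\cG_C\otimes\Lambda)$ and $p\in\Sigma$. The bundle $\cI_{L_p}\otimes\Lambda$ is
globally generated, and $r_p$ is surjective on it. So it has a section $u'$ with $r_p(u')=r_p(u)$.
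Since $u'_{++}(p)=0$ and $\Tr r_p(u)=0$, the section $\tr u'$ vanishes at $p$. By (G2) for $L_p$,
there is a section $u''$ of $\cI_{L_p}\otimes\Lambda\otimes\cO_C(-p)$ with $\tr u''=\tr u'$.

Now $u_p=u'-u''$ is a traceless section of $\cI_{L_p}\otimes\Lambda$. It satisfies
$r_p(u_p)=r_p(u)$, and $r_{p'}(u_p)=0$ for $p'\neq p$. Therefore $u-\sum_pu_p$ is a traceless
section of $\cI_L\otimes\Lambda$. Statement (2) follows from Lemma~\ref{lemm:span}.
\end{proof}

\subsection{Removing the obstructions}\label{subsect:kill}
For a vector bundle $\cF$ on $\bP^3$ and a smooth curve $C$, the surjection $\cO\rightarrow\cO_C$
induces a Gysin map
$$\Gys_C:H^0(C,\cF_C\otimes\Lambda)=\Ext^2_\cO(\cO_C,\cF)\rightarrow H^2(\bP^3,\cF),$$
which is natural in $\cF$.

\begin{proof}[Proof of Theorem~\ref{theo:small}]
Let $J$ be the image of $H^2(\cG)$ in $H^2(\cEnd(E))=\Ext^2(E,E)$. By (\ref{eqn:G}) and
Lemma~\ref{lemm:theta}, it has codimension at most eight.

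\emph{Choice of the curves.} By Proposition~\ref{prop:curve}(1), Theorem~\ref{theo:gysin} below
applies to $\cG$. Together with Proposition~\ref{prop:curve}(2), it shows that $J$ lies in the span
of the classes
$$\Gys_C(\psi\phi),\qquad\phi\text{ full},\quad\phi\psi=0,$$
even if $C$ is confined to a dense open subset of $\cR^\circ$. The curves missing finitely many
given curves form such a subset. We can therefore choose, one at a time, pairwise disjoint curves
$C_1,\ldots,C_s$, good spinor modules $L_i$ on $C_i$, and full homomorphisms
$\phi_i:E\rightarrow L_i$, so that
\begin{equation}\label{eqn:J}
J\subset J':=\sum_{i=1}^s\{\Gys_{C_i}(\psi\phi_i):\ \phi_i\psi=0\}.
\end{equation}
Put $N=\bigoplus L_i$, and define $E'$ by
$$0\rightarrow E'\stackrel{\iota}{\rightarrow}E\stackrel{(\phi_i)}{\longrightarrow}N\rightarrow0.$$

Assertion (1) holds by Lemmas~\ref{lemm:deform}, \ref{lemm:E0}, and \ref{lemm:M}. By (G1) we have
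$\Ext^j(E,N)=0$ for $j\ge1$, which gives (2).

\emph{The obstruction space.} Write $\Lambda_i$ for the determinant of the normal bundle of $C_i$.
Duality for the embedding $C_i\subset\bP^3$ gives
$$\Ext^j(L_i,E)=H^{j-2}(\cHom(L_i,E_{C_i})\otimes\Lambda_i),\qquad
\cExt^j(L_i,L_i)={\textstyle\bigwedge^j}N_{C_i/\bP^3}.$$
So $\Ext^3(N,E)=0$ by (G1). The curves are disjoint and their normal bundles have no $H^1$, so
$\Ext^2(N,N)=\bigoplus H^0(\Lambda_i)$. Thus we have an exact sequence
$$\Ext^2(N,E')\rightarrow\Ext^2(N,E)\rightarrow\bigoplus H^0(\Lambda_i)
\rightarrow\Ext^3(N,E')\rightarrow0,$$
whose second arrow is $(\psi_i)\mapsto(\phi_i\psi_i)$. That arrow is surjective because the $\phi_i$
are full. Hence $\Ext^3(N,E')=0$, and we obtain an exact sequence
$$\Ext^2(N,E')\rightarrow\Ext^2(E,E')\rightarrow\Ext^2(E',E')\rightarrow0.$$

Identify the middle term with $\Ext^2(E,E)$ using (2). The first arrow then factors as
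$$\Ext^2(N,E')\rightarrow\Ext^2(N,E)\rightarrow\Ext^2(E,E).$$
The left map has image $\{(\psi_i):\phi_i\psi_i=0\text{ for all }i\}$. The right map sends
$(\psi_i)$ to $\sum\Gys_{C_i}(\psi_i\phi_i)$, as one sees by factoring $\phi_i$ through $E_{C_i}$.
We conclude that
$$\Ext^2(E',E')\simeq\Ext^2(E,E)/J',$$
which has dimension at most eight by (\ref{eqn:J}).
\end{proof}

\begin{rema}
The degree of the discriminant enters through (\ref{eqn:pos}). On a rational curve of degree $d$,
the bundle $\Lambda$ has degree $4d-2$, and this must exceed half of $|\Sigma|=7d$ by a small margin.
Thus the construction depends on the ampleness of $-(K_{\bP^3}+\frac12D)$.
\end{rema}

\section{Background on rational curves}\label{sect:back}
This section is independent of the others. We keep the notation $\Lambda$, $\tw k$, and $\Gys_C$
for smooth rational curves of any fixed degree $d$.

\begin{theo}\label{theo:gysin}
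Let $\cG$ be a vector bundle on $\bP^3$. Let $\cR'$ be a dense open subset of the Hilbert scheme of
smooth rational curves of degree $d$, such that $H^1(\cG_C\otimes\Lambda\tw{-1})=0$ for all
$C\in\cR'$. Then the images of the maps $\Gys_C$, for $C\in\cR'$, span $H^2(\bP^3,\cG)$.
\end{theo}
\begin{proof}
Put $\cF=\cG^\vee(-4)$. By Serre duality, the hypothesis says that $H^0(\cF_C\tw1)=0$, and $\Gys_C$
is dual to the restriction map $H^1(\cF)\rightarrow H^1(\cF_C)$. So we must show that a class
$\xi\in H^1(\cF)$ vanishing on every $C\in\cR'$ is zero. Let $\cT\rightarrow\bP^3$ be the affine
bundle under $\cF$ classified by $\xi$.

Let $\cC\rightarrow\cR'$ be the universal curve, with evaluation map
$\epsilon:\cC\rightarrow\bP^3$. Since $H^0(\cF_C)=0$, the spaces $H^1(\cF_C)$ form a vector bundle on
the smooth variety $\cR'$, whose space of sections is $H^1(\cC,\epsilon^*\cF)$. Hence
$\epsilon^*\xi=0$, and $\epsilon$ lifts to a morphism $s:\cC\rightarrow\cT$.

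The normal bundles of our curves are globally generated. So $\epsilon$ is smooth, and
$$T_{\cC/\bP^3}|_C=\ker\left(H^0(N_{C/\bP^3})\otimes\cO_C\rightarrow N_{C/\bP^3}\right)$$
is a sum of copies of $\cO_C\tw{-1}$. The derivative of $s$ along the fibers of $\epsilon$ is a
homomorphism $T_{\cC/\bP^3}\rightarrow\epsilon^*\cF$. It vanishes on each $C$, because
$H^0(\cF_C\tw1)=0$.

The nonempty fibers of $\epsilon$ are irreducible, since the parametrizations of degree $d$ sending
$0\in\bP^1$ to a given point form an open subset of a linear space. So $s$ is constant on these
fibers, and it descends to a section of $\cT$ over the open set $\epsilon(\cC)$. This open set
contains a complete curve, so its complement contains no surface. By Hartogs' theorem the section
extends to $\bP^3$. Thus $\xi=0$.
\end{proof}

This completes the proof of Theorem~\ref{theo:small}, and with it the proofs of
Theorems~\ref{theo:IHC} and \ref{theo:critrat}. Two problems remain untouched.

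\begin{ques}
Does the integral Hodge conjecture hold for smooth cubic sixfolds that contain no three-plane?
\end{ques}

\begin{ques}
Is a smooth cubic sixfold containing $\Pi$ irrational when its Hodge classes of degree six are
spanned by $h^3$ and $[\Pi]$?
\end{ques}

\end{document}
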